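# Eulerian chaos for the two-dimensional Navier–Stokes equations with white noise and a periodic force

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the full two-dimensional Navier–Stokes equations, driven by nondegenerate additive white noise and a smooth time-periodic force on four Fourier modes, can have a positive top Lyapunov exponent. This holds at every viscosity, for every sufficiently small noise amplitude and a suitable force. Without noise we obtain hyperbolic strange attractors of any unstable dimension, whose basins contain any prescribed ball. Both results rest on a universality theorem: a four-mode force can make the solution map approximate any finite-dimensional smooth map. Its proof makes the true equation carry out a splitting of its nonlinearity into triads.

## 1. Introduction

### 1.1 Setting

Let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, $\mathbb Z_*^2=\mathbb Z^2\setminus\{0\}$ and $e_k=e^{ik\cdot x}$. Let $H^s$ be the space of real mean-zero functions with norm $|\omega|_s^2=\sum|k|^{2s}|\hat\omega(k)|^2$. Write
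$$H=H^0,\qquad |\cdot|=|\cdot|_0,\qquad \|\cdot\|=|\cdot|_{10},$$
and let $B_R$ be the ball of radius $R$ in $H$. Put $E_k=\operatorname{span}_{\mathbb R}\{\cos k\cdot x,\sin k\cdot x\}$. Let $H_N$ be the sum of the $E_k$ with $|k|\le N$, and let $P_N$ be the orthogonal projection onto it.

Set $K=\nabla^\perp\Delta^{-1}$, $B(a,b)=Ka\cdot\nabla b$ and $Q(a,b)=B(a,b)+B(b,a)$. The vorticity equation and its linearisation are
$$d\omega=(\nu\Delta\omega-B(\omega,\omega)+f(t))\,dt+\varepsilon\,dW,\tag{1.1}$$
$$\partial_tw=\nu\Delta w-Q(\omega,w).\tag{1.2}$$
The noise is $W=\sum_{k\in\mathbb Z^2_*}q_kb_k(t)\varphi_k$. Here the $b_k$ are independent Brownian motions, and $\varphi_k,\varphi_{-k}$ are the normalised cosine and sine in $E_k$. We assume that, for some $c_0,\alpha>0$,
$$q_k\ge c_0|k|^{-\alpha},\qquad \sum q_k^2|k|^{20}<\infty.\tag{N}$$
An example is $q_k=|k|^{-\alpha}$ with $\alpha>11$.

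Let $J_{t,t'}$ be the solution operator of (1.2). If $f$ has period $T$, a *stationary measure* is an invariant probability measure of the Markov chain $\omega(jT)$ on $H$. For an ergodic one, Kingman's theorem defines the top Lyapunov exponent
$$\lambda_1=\lim_{j\to\infty}\frac1{jT}\log\|J_{0,jT}\|_{H\to H}=\lim_{j\to\infty}\frac1{jT}\,\mathbb E\log\|J_{0,jT}\|_{H\to H}\quad\text{a.s.}$$
*Eulerian chaos* means $\lambda_1>0$.

### 1.2 Previous results

Positive exponents are known for finite-dimensional models. Bedrossian and Punshon-Smith [5], building on their work with Blumenthal [4], treated Galerkin truncations of the stochastic equation. Agazzi, Mattingly and Melikechi [1] treated random splittings of truncated Euler equations.

For the full equation with nondegenerate noise, Hairer, Punshon-Smith, Rosati and Yi [9] proved $\lambda_1>-\infty$, with a negative lower bound. Lian, Liu and Lu [12], and Punshon-Smith and Rosati [14], proved the Furstenberg–Khasminskii formula, which leaves the sign undetermined. The paper [14] describes positivity as "widely open for SPDEs". Hairer and Stacy [10] obtained a positive *transverse* exponent for degenerate noise. It belongs to an unstable stationary measure carried by an invariant subspace.

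Without noise, Ruelle and Takens [15] proposed that forced fluids have strange attractors. Cadiot [6] recently gave a computer-assisted proof of a horseshoe in a symmetry class of Kolmogorov flow. His force is steady and explicit, but a horseshoe does not give chaos for an open set of initial data. Strange attractors have been constructed for other fluid equations: the Boussinesq system [18], and invariant families of Euler flows on high-dimensional manifolds [17].

In control theory, Agrachev and Sarychev [2] showed that four modes suffice to steer one given state approximately to another.

### 1.3 New results

Let $\mathcal F=E_{(1,0)}\oplus E_{(1,1)}$, a space of dimension four. A *pulse of length $T$* is a force $f\in C_c^\infty((0,T);\mathcal F)$.

**Theorem 1 (Eulerian chaos).** *Let $\nu,\lambda>0$ and assume (N). There are a pulse $f_0$ of length $1$ and $\varepsilon_0>0$ with the following property. For $0<\varepsilon<\varepsilon_0$ put*
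$$\ell=\log(1/\varepsilon),\qquad n=\lceil\ell^2\rceil,\qquad m=\lceil\ell^5\rceil.$$
*Let $f$ have period $2n+m$ and consist of a pause ($f=0$) of length $2n$ followed by $m$ copies of $f_0$. Then (1.1) has a stationary measure, and every ergodic stationary measure satisfies $\lambda_1\ge\lambda$.*

Uniqueness of stationary measures under periodic forcing is studied in [7, 13]. We do not need it.

Write $S_t^f$ for the time-$t$ solution map of (1.1) with $\varepsilon=0$, and put $S_t=S_t^0$.

**Theorem 2 (strange attractors).** *Let $\nu,T,R>0$, and let $d\ge1$ and $p\ge3$ be integers. There are a pulse $f$ of length $T$ and an open set $U\supset B_R$ in $H$ such that $\Phi=S_T^f$ maps $U$ into $U$ and the following hold.*

1. *The set $\mathcal A=\bigcap_j\Phi^j(U)$ is compact and attracts $U$. The map $\Phi|_{\mathcal A}$ is topologically conjugate to the shift on the solenoid $\{(\vartheta_j)\in(\mathbb T^d)^{\mathbb Z}:\vartheta_{j+1}=p\vartheta_j\}$.*
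2. *There is an invariant cone field on $U$, each cone containing a $d$-dimensional subspace. Under $D\Phi^j$, vectors in the cones grow at least like $c(p-1)^j$. Vectors that never enter the cones decay at least like $C2^{-j}$.*

Thus *every* initial datum in $B_R$ has $d$ exponentially unstable directions.

**Theorem 3 (universality).** *Let $\nu,T,R,\eta>0$, let $N,r\ge1$ be integers, and let $G:H_N\to H_N$ be any $C^r$ map. There is a pulse $f$ of length $T$ with*
$$\|S_T^f-G\circ P_N\|_{C^r(B_R;H)}<\eta.$$

To my knowledge, Theorem 1 gives the first positive exponent for the untruncated equation with nondegenerate noise, and Theorem 2 gives the first strange attractor for the two-dimensional Navier–Stokes equations with a body force. Theorem 3 extends approximate controllability from single states to maps.

**Scope.** Our force is specially constructed, and in Theorem 1 its period depends on $\varepsilon$. We do not prove the conjecture that $\lambda_1>0$ for $f=0$ and all small $\nu$. We also do not obtain a strange attractor for a steady force.

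### 1.4 Method

The idea we take from [1] is to split the Euler nonlinearity into single triad interactions, and to exploit their shears and the Lie brackets of their linearisations. In [1] the splitting is a model that replaces the equation. Here a force makes the true equation perform it. We isolate the linearised triads, show that their brackets generate all traceless finite matrices, and then use one nonlinear interaction as a multiplication gate. This gives Theorem 3, and Theorem 2 follows.

The last step of [1] compares $\lambda_1$ with the sum of all exponents. That comparison is unavailable for a parabolic equation. Moreover, white noise eventually destroys any invariant cone. A rare excursion could then send the tangent vector to high frequencies, where it would lose everything it had gained. Section 5 proves a small-ball estimate that limits this loss to a power of $\log(1/\varepsilon)$ per unit time. That noise destabilises high-frequency tangent vectors is an insight of [9]. We prove the form we need by a two-point comparison.

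We use without proof the standard well-posedness, smoothing, backward uniqueness and moment theory of (1.1); see [11, 16].

## 2. Basic estimates

With $k\times l=k_1l_2-k_2l_1$, we have
$$Q(e_k,e_l)=\gamma(k,l)e_{k+l},\qquad \gamma(k,l)=(k\times l)(|k|^{-2}-|l|^{-2}).\tag{2.1}$$
We set $\gamma=0$ if an argument vanishes. In particular, $B(\xi,\xi)=0$ for $\xi\in E_k$.

For real or complex functions,
$$\begin{aligned}|B(a,b)|_{-1}&\le C|a|_{1/2}|b|,& |B(a,b)|_{-3/2}&\le C|a||b|,\\ |Q(a,b)|&\le C|a|_1|b|_1,& |Q(a,b)|_{-4}&\le C|a|_{-1}|b|_{-1}.\end{aligned}\tag{2.2}$$
The first three follow from $B(a,b)=\operatorname{div}(bKa)$ and Sobolev embedding. The last follows from $|\gamma(k,l)|\le2|k+l|^2/(|k||l|)$.

For real $\omega$ and $|s|\le6$,
$$|\operatorname{Re}\langle Q(\omega,y),y\rangle_s|\le C\|\omega\|\,|y|_s^2.\tag{2.3}$$
Indeed, $Ky\cdot\nabla\omega$ is of order $-1$ in $y$, and $K\omega\cdot\nabla$ is skew in $L^2$. Its commutator with $|\nabla|^s$ is estimated using $|l|\,\big||k+l|^s-|l|^s\big|\le C|k|^{|s|+2}|l|^s$.

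We use Dirichlet quotients, as in [3]. Put $\Lambda_s(y)=|y|_{s+1}^2/|y|_s^2$ and $\Lambda=\Lambda_0$. By Cauchy–Schwarz, $\Lambda_{s+1}\ge\Lambda_s$. Let $y$ solve (1.2) with any real coefficient $\omega$. Then (2.3) gives, for $-5\le s\le1$,
$$\frac d{dt}\log|y|_s=-\nu\Lambda_s(y)+O(\|\omega\|),\qquad \frac d{dt}\log\Lambda_s(y)\le C\|\omega\|.\tag{2.4}$$
In particular, a nonzero solution never vanishes. If $\|\omega\|\le1/\tau$ on $[0,\tau]$, integration gives
$$|y(t')|_s\le C|y(t)|_s\qquad(0\le t\le t'\le\tau),\tag{2.5}$$
$$|y(\tau)|_s\ge c\,e^{-C\tau\Lambda_s(y(0))}|y(0)|_s,\tag{2.6}$$
$$\tau\Lambda(y(\tau))\le C_0\Big(1+\log^+\frac{|y(0)|}{|y(\tau)|}\Big).\tag{2.7}$$
For (2.7), use $\Lambda(y(t))\ge c\Lambda(y(\tau))$. All these constants depend only on $\nu$.

## 3. Proof of Theorem 3

We allow initial data in the complexification $H_{\mathbb C}$, so that Cauchy's estimates will control derivatives. Forces remain real. Let
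$$X_t=C([0,t];H_{\mathbb C})\cap L^2(0,t;H^1_{\mathbb C}).$$
By (2.2) and interpolation,
$$\|B(a,b)\|_{L^2(0,t;H^{-1})}\le Ct^{1/4}\|a\|_{X_t}\|b\|_{X_t}.\tag{3.1}$$
By the implicit function theorem, the data having a solution in $X_t$ form an open set containing $H$, and $S_t^f$ is holomorphic on it.

Call a continuous map $F:H_{\mathbb C}\to H_{\mathbb C}$ *realisable* if, for every compact $\mathcal K\subset H_{\mathbb C}$ and every $\eta>0$, there is a pulse $f$ of length $t<\eta$ such that $S_t^f$ is defined and $\eta$-close to $F$ on $\mathcal K$. Let $\mathcal R$ be the set of realisable maps. Pulses can be concatenated, so continuity gives the following rule.

**Closure rule.** Let $F$ be continuous. Suppose that for every compact $\mathcal K$ and $\eta>0$ there are $F_1,F_2\in\mathcal R$ and $0\le\delta<\eta$ such that $F_2\circ S_\delta\circ F_1$ is defined and $\eta$-close to $F$ on $\mathcal K$. Then $F\in\mathcal R$.

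Lemma 3.2 shows that $\mathcal R$ contains the identity. Hence $\mathcal R$ is closed under composition and under uniform convergence on compact sets. This includes strong limits of sequences of bounded linear operators.

### 3.1 Short-time limits

**Lemma 3.1.** *Let $\zeta_\delta,g_\delta\in C([0,1];H_N)$ converge uniformly to $\zeta,g$ as $\delta\to0$. Consider*
$$\partial_tv=\nu\Delta v-B(v,v)+\delta^{-1}\big[Q(\zeta_\delta(t/\delta),v)+g_\delta(t/\delta)\big].\tag{3.2}$$
*For $v(0)$ in a bounded subset of $H_{\mathbb C}$ and small $\delta$, the solution exists on $[0,\delta]$. It differs by $O(\delta^{1/4})$ in $X_\delta$ from the solution with $B(v,v)$ deleted. Uniformly for $v(0)$ in compact sets, $v(\delta)\to y(1)$, where $y'=Q(\zeta,y)+g$ and $y(0)=v(0)$.*

*Proof.* Replace $-B(v,v)$ by a given term $h$. Since $\zeta_\delta$ is real, (2.3) and the energy inequality give
$$\|v\|_{X_\delta}\le C\big(|v(0)|+\sup|g_\delta|+\|h\|_{L^2H^{-1}}\big),$$
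with $C$ independent of $\delta$. The first two claims follow from (3.1) by contraction.

The time-$\delta$ maps of the equation with $h=0$ are affine and uniformly Lipschitz. It therefore suffices to prove their convergence when $v(0)$ is a trigonometric polynomial. In that case $y$ is bounded in $H^2$ by (2.3). Thus $y(t/\delta)$ solves the equation with $h=0$ up to a residual tending to zero in $L^1(0,\delta;H_{\mathbb C})$. The energy inequality concludes the proof. ∎

In particular,
$$S_\delta-e^{\nu\delta\Delta}\to0\quad\text{uniformly on bounded subsets of }H_{\mathbb C}.\tag{3.3}$$

Write $L_\xi=Q(\xi,\cdot)$. For $\xi\in E_k$ this is a skew-adjoint operator plus a bounded one. It generates a group with $\|e^{tL_\xi}\|_{\rm op}\le e^{C|t|}$.

**Lemma 3.2.** *All translations by elements of $H$ are realisable. So is $e^{L_\xi}$, for every $k$ and every $\xi\in E_k$.*

*Proof.* The first part is the saturation argument of [2, 8]. Taking $\zeta_\delta=0$ and $g_\delta$ a fixed pulse in Lemma 3.1 realises translations by $\mathcal F$. Let $\mathcal T$ be the closed subspace of those $\xi$ for which all translations by $t\xi$, $t\in\mathbb R$, are realisable.

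Let $\xi\in\mathcal T$ be a trigonometric polynomial, and write an unforced solution as $\delta^{-1/2}\xi+v$. Then $v$ solves (3.2) with
$$\zeta_\delta=-\delta^{1/2}\xi,\qquad g_\delta=-B(\xi,\xi)+\nu\delta^{1/2}\Delta\xi.$$
By the closure rule, translation by $-B(\xi,\xi)$ is realisable.

Suppose $E_k,E_l\subset\mathcal T$. Taking $\xi=a\pm b$ with $a\in E_k$ and $b\in E_l$ gives $Q(a,b)\in\mathcal T$. If $\gamma(k,l)\ne0$, these vectors span $E_{k+l}+E_{k-l}$.

We first obtain the mode $(0,1)$. We may then pass from any $l$ with $|l|>1$ to $l+j$, for any unit lattice vector $j$ not parallel to $l$. Starting from $(1,1)$, such steps cover the first quadrant, and through $(2,0)$ they cover the fourth. Since $E_k=E_{-k}$, we get $\mathcal T=H$.

For $\xi\in E_k$, write an unforced solution as $-\delta^{-1}e^{\nu t\Delta}\xi+v$. Now $\zeta_\delta(t)=e^{\nu\delta t\Delta}\xi$ and $g_\delta=0$. Lemma 3.1 and the closure rule give $e^{L_\xi}\in\mathcal R$. ∎

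### 3.2 Splitting into triads

Let $\Pi_l$ be the orthogonal projection onto $E_l$, and put $R_l=I-2\Pi_l$.

**Lemma 3.3.** *Every $R_l$ is realisable.*

*Proof.* Fix $k$, and put $A=L_{\cos k\cdot x}$ and $A'=L_{\sin k\cdot x}$. By (2.1), $[A,A']e_l=\frac i2D_k(l)e_l$, where $D_k(\pm k)=0$ and otherwise
$$D_k(l)=(k\times l)^2\big(|k|^{-2}-|l|^{-2}\big)\big(|l-k|^{-2}-|l+k|^{-2}\big).$$
These diagonal brackets come from [5]. Related Lie algebra computations in infinite dimensions appear in [12, 14]. We need to realise the corresponding flows.

Let $M_h=e^{hA}e^{hA'}e^{-hA}e^{-hA'}$. We claim that $\|M_h\|_{\rm op}\le1+Ch^2$ for small $h$. Along the flow of $L_\xi$, the derivative of $|y|^2$ is
$$\beta_\xi(y)=2\operatorname{Re}\langle Ky\cdot\nabla\xi,y\rangle.$$
This form is bounded on $H^{-1}\times H$ and on $H\times H^{-1}$, and $A,A':H\to H^{-1}$ are bounded. So both relevant forms $\beta_\xi$ change by $O(h)|y|^2$ along the four flows making up $M_h$. The four first-order contributions to $|M_hy|^2-|y|^2$ cancel in pairs, which proves the claim.

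Taylor expansion on trigonometric polynomials gives $M_he_l=e^{ih^2D_k(l)/2}e_l+O(h^3)$. By the claim and telescoping, $(M_{\sqrt{t/j}})^j$ converges strongly, as $j\to\infty$, to the unitary multiplier $e^{itD_k(l)/2}$. Exchanging $A$ and $A'$ handles $t<0$. These multipliers are therefore realisable.

Let $\mathcal L\subset\mathbb Z_*^2$ be finite and contain no pair $\pm l$. We show that the functions $k\mapsto D_k(l)$, $l\in\mathcal L$, are linearly independent. A relation on the lattice is an identity of rational functions of $k\in\mathbb C^2$. The function $D_k(l)$ has a pole along the complex line $k_1+ik_2=l_1+il_2$, because neither $k\times l$ nor $|k|^2-|l|^2$ vanishes identically there. No other function in the family has a pole along that line. So the relation is trivial.

Products of our multipliers can thus have arbitrary phases on $\mathcal L$, with the opposite phases on $-\mathcal L$. Letting $\mathcal L\cup-\mathcal L$ exhaust the lattice gives $R_l$ as a strong limit. ∎

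**Proposition 3.4.** *Every bounded linear operator on $H$, extended complex-linearly, is realisable.*

*Proof.* Call a real operator $X$ a finite matrix if $X=P_NXP_N$ for some $N$. Let $\mathfrak g$ be the set of finite matrices with $e^{tX}\in\mathcal R$ for all real $t$. By the finite-dimensional product formulas, $\mathfrak g$ is a Lie algebra. It is invariant under conjugation by each $R_l$.

*Step 1: isolating a triad.* Let $a,b\in\mathbb Z_*^2$ with $a\ne\pm b$, and let $z\in\mathbb C$. Put $A=L_\xi$ with $\xi=ze_{b-a}+\bar ze_{a-b}$. The operator
$$A_1=\tfrac12(A-R_aAR_a)=\Pi_aA(I-\Pi_a)+(I-\Pi_a)A\Pi_a$$
is a finite matrix. The realisable operator $F_h=e^{hA/2}R_ae^{-hA/2}R_a$ has norm at most $e^{C|h|}$. On each $H_N$ it equals $e^{hA_1}+O(h^2)$. Since $e^{hA_1}$ preserves $H_N$ for large $N$, telescoping gives $(F_{t/j})^j\to e^{tA_1}$ strongly. Thus $A_1\in\mathfrak g$, and so
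$$Y_z^{ba}:=\tfrac12(A_1-R_bA_1R_b)=\Pi_bA\Pi_a+\Pi_aA\Pi_b\in\mathfrak g.$$

Define the shear $N_z^{ba}$ by $e_a\mapsto ze_b$ and $e_{-a}\mapsto\bar ze_{-b}$, with all other $e_l$ sent to zero. By (2.1),
$$Y_z^{ba}=\gamma(b-a,a)N_z^{ba}+\gamma(a-b,b)N_{\bar z}^{ab}.\tag{3.4}$$

*Step 2: all shears.* Write $a\to b$ if $\gamma(b-a,a)\ne0$, that is, if $a\times b\ne0$ and $|b-a|\ne|a|$. Write $a\Rightarrow b$ if $a\ne\pm b$ and $N_z^{ba}\in\mathfrak g$ for all $z$. When $E_a,E_b,E_d$ are distinct,
$$[Y_z^{db},N_1^{ba}]=\gamma(d-b,b)N_z^{da},\qquad [N_1^{db},Y_z^{ba}]=\gamma(b-a,a)N_z^{da}.$$
So either of $a\Rightarrow b\to d$ and $a\to b\Rightarrow d$ implies $a\Rightarrow d$, provided $a\ne\pm d$.

For any $b,b'\in\mathbb Z^2_*$, we have $b\to d\to b'$ for all $d$ outside finitely many lines and circles. Hence in a relation $a\Rightarrow b$ we may replace $b$ by any $b'\ne\pm a$. Likewise we may replace $a$ by any $a'\ne\pm b$.

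For $a=(1,1)$ and $b=(1,0)$, the coefficients in (3.4) are $\frac12$ and $0$, so $a\Rightarrow b$. It follows that $a\Rightarrow b$ whenever $a\ne\pm b$.

*Step 3: all operators.* The matrices $N_z^{ba}$ and $N_z^{-b,a}$ span all real linear maps $E_a\to E_b$. These off-diagonal blocks generate $\mathfrak{sl}(H_N)$. Hence $M\oplus I\in\mathcal R$ for every $M\in SL(H_N)$.

If $\det M>0$, compensate the determinant by rescaling one basis vector $\varphi_k$, and let $|k|\to\infty$. The strong limit is $M\oplus I$, which is therefore realisable. Singular matrices are limits of matrices of positive determinant, so they are covered too.

Finally, any bounded $M$ is the strong limit of $P_NMP_N+(I-P_{N+1})$. Each of these operators is a singular matrix on $H_{N+1}$, extended by the identity. ∎

### 3.3 Multiplication

**Proposition 3.5.** *Let $\pi:\mathbb R^a\to\mathbb R^b$ be polynomial. Then $\iota\circ\pi\circ\rho\in\mathcal R$ for all bounded linear $\rho:H\to\mathbb R^a$ and $\iota:\mathbb R^b\to H$.*

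*Proof.* The maps $\pi$ with this property include all affine maps and are closed under composition. So it suffices to treat $\pi(y)=(y,y_iy_j)$.

Let $\varphi=\cos x_1$ and $\psi=\cos(x_1+x_2)$. Then $Q(\varphi,\psi)$ is a nonzero element of $E_{(0,1)}\oplus E_{(2,1)}$. Let $\iota_0$ be a linear injection of $\mathbb R^a$ into the trigonometric polynomials with frequencies $|k|\ge3$. Put
$$A_hy=h(y_i\varphi+y_j\psi)+h^2\iota_0y.$$
Fix $\delta>0$. Taylor expansion of $S_\delta$ at zero gives, uniformly for bounded complex $y$,
$$S_\delta(A_hy)=h\,e^{\nu\delta\Delta}(y_i\varphi+y_j\psi)+h^2\big(e^{\nu\delta\Delta}\iota_0y-y_iy_j\psi_*\big)+O(h^3),$$
where
$$\psi_*=\int_0^\delta e^{-3\nu t}e^{\nu(\delta-t)\Delta}Q(\varphi,\psi)\,dt\ne0.$$

The spaces $\mathcal F$, $\mathbb R\psi_*$ and $e^{\nu\delta\Delta}\iota_0\mathbb R^a$ are mutually orthogonal. So there is a bounded linear $M:H\to\mathbb R^{a+1}$ that kills the first-order term and sends the coefficient of $h^2$ to $(y,y_iy_j)$. Then
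$$(h^{-2}\iota M)\circ S_\delta\circ(A_h\rho)\to\iota\circ\pi\circ\rho\qquad(h\to0)$$
uniformly on bounded sets. Since $\delta$ is arbitrary, Proposition 3.4 and the closure rule finish the proof. ∎

### 3.4 From compact sets to balls

We may assume that $G$ is polynomial and $\eta<1/3$. Let $\mathbb B$ be the ball of radius $R+1$ in $H_{\mathbb C}$. By (3.3), choose $\delta<T/3$ so small that:

- $GP_NS_\delta$ is $\eta$-close to $GP_N$ on $\mathbb B$;
- $|S_t(y)-x|\le|y-x|+\eta$ whenever $t\le2\delta$, $x\in GP_N(\mathbb B)$ and $|y-x|\le1$.

Duhamel's formula and the $H^{-3/2}$ bound in (2.2) show that $S_\delta(\mathbb B)$ is bounded in $H^{1/4}$. Its closure $\mathcal K$ is therefore compact.

Put $t_0=T-3\delta$, and consider the realisable maps
$$F_1=hI,\qquad F_2=G\circ\big(h^{-1}e^{-\nu t_0\Delta}P_N\big).$$
Since $S_{t_0}(0)=0$ and $DS_{t_0}(0)=e^{\nu t_0\Delta}$, the map $F_2S_{t_0}F_1$ is $\eta$-close to $GP_N$ on $\mathcal K$ for small $h$. With a further error of at most $\eta$, replace $F_2$ and then $F_1$ by the solution maps of pulses $f_2,f_1$ of lengths $t_2,t_1<\delta$. Then
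$$S_{2\delta-t_1-t_2}\circ S^{f_2}_{t_2}\circ S_{t_0}\circ S^{f_1}_{t_1}\circ S_\delta$$
is the solution map of a pulse of length $T$, and it is $4\eta$-close to $GP_N$ on $\mathbb B$. Both maps are holomorphic. By Cauchy's estimates, their distance in $C^r(B_R)$ is at most $C_r\eta$. Since $\eta$ was arbitrary, Theorem 3 follows. ∎

## 4. Proof of Theorem 2

We realise a version of the Smale–Williams solenoid. Choose $2d$ distinct elements $\varphi^1,\dots,\varphi^d,\psi^1,\dots,\psi^d$ of the basis $(\varphi_k)$. Let $\omega^\perp$ be the component of $\omega$ orthogonal to all of them. With $\rho=4R$, put
$$z_j=1+\frac{\langle\omega,\psi^j\rangle+i\langle\omega,\varphi^j\rangle}{\rho},\qquad \theta=(\arg z_j)_{j\le d},\qquad y=\Big((|z_j|-1)_{j\le d},\ \frac{\omega^\perp}\rho\Big).$$
Then $(\theta,y)$ are coordinates on the bounded open set $U=\{|y|<1/2\}$, with $\theta\in\mathbb T^d$. The coordinate map and its inverse have bounded first and second derivatives. Since $|y|\le|\omega|/\rho$, we have $B_R\subset U$.

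Call a $C^1$ map on $U$ *admissible* if it has the form
$$(\theta,y)\mapsto\big(p\theta+a(\theta,y),\ b(\theta,y)\big),\qquad |a|,\ |b|,\ \|Da\|_{\rm op},\ \|Db\|_{\rm op}\le\tfrac14.$$
On $U$, the map $(\theta,y)\mapsto(p\theta,0)$ equals $G\circ P_N$ for some $N$ and some smooth $G$. By Theorem 3 there is a pulse for which $\Phi$ is admissible, even with $\frac18$ in place of $\frac14$.

An admissible map sends $U$ into $U$. If its derivative sends $(\dot\theta,\dot y)$ to $(\dot\theta',\dot y')$, then
$$|\dot\theta'-p\dot\theta|,\ |\dot y'|\le\tfrac12\max(|\dot\theta|,|\dot y|).$$
Hence the cone $\mathcal C=\{|\dot y|\le|\dot\theta|\}$ is invariant, and $|\dot\theta'|\ge(p-1)|\dot\theta|$ inside it. Outside it, $|\dot y'|\le|\dot y|/2$. This proves part 2, and it applies equally to any composition of admissible maps.

By parabolic smoothing, $\Phi(U)$ has compact closure in $U$. So $\mathcal A$ is compact and invariant, and it attracts $U$. By backward uniqueness, its points correspond bijectively and homeomorphically to the two-sided orbits $(\theta_j,y_j)_{j\in\mathbb Z}$ in $U$. For such an orbit put
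$$u_j=\sum_{i\ge0}p^{-i-1}a(\theta_{j+i},y_{j+i}),\qquad \vartheta_j=\theta_j+u_j.$$
Then $\vartheta_{j+1}=p\vartheta_j$. This defines a continuous equivariant map from $\mathcal A$ to the solenoid.

The orbits over a given $(\vartheta_j)$ correspond exactly to the bounded solutions of
$$u_j=\frac{u_{j+1}+a(\vartheta_j-u_j,y_j)}p,\qquad y_{j+1}=b(\vartheta_j-u_j,y_j).$$
The right sides define a contraction on bounded sequences with $|y_j|\le\frac14$, in the norm $\sup_j\max(|u_j|,|y_j|)$. So there is exactly one solution. Our map is thus a continuous bijection of compact spaces, which proves part 1. ∎

## 5. A small-ball estimate for the tangent vector

All constants in this section depend only on $\nu$ and the noise coefficients. In particular, **they do not depend on $f$ or $\varepsilon$**.

We first show that some perturbation of the vorticity moves a definite part of any tangent vector to low frequencies.

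**Lemma 5.1.** *Let $|w|=1$ and $\Lambda(w)\le L$. There is $\xi\in H_{4\sqrt L}$ with $|\xi|_{-1}\le1$ such that $y=Q(\xi,w)$ satisfies*
$$|y|_{-5}\ge cL^{-1/2},\qquad \Lambda_{-5}(y)\le C.$$

*Proof.* Interpolation gives $|w|_{-1}^2\ge1/L$. The modes $|l|>2\sqrt L$ contribute at most $1/(4L)$ to $|w|_{-1}^2$.

For $j\in\{(1,0),(0,1),(1,1)\}$ and $l\ne j$,
$$|\gamma(j-l,l)|=\frac{|j\times l|\,\big||j|^2-2j\cdot l\big|}{|l|^2|j-l|^2}.$$
The three numerators are
$$|l_2(2l_1-1)|,\qquad |l_1(2l_2-1)|,\qquad 2|(l_2-l_1)(l_1+l_2-1)|.$$
They have no common zero in $\mathbb Z_*^2$. Their quadratic parts have no common zero in $\mathbb R^2\setminus\{0\}$. Therefore
$$\sum_j|\gamma(j-l,l)|^2|j-l|^2\ge c|l|^{-2}\qquad(l\in\mathbb Z_*^2).$$

It follows that, for one of the three $j$, the functional
$$\xi\mapsto\widehat{Q(\xi,w)}(j)=\sum_l\gamma(j-l,l)\hat\xi(j-l)\hat w(l)$$
has norm at least $c|w|_{-1}$ on the complexification of $(H_{4\sqrt L},|\cdot|_{-1})$. The real or imaginary part of a maximiser gives $|y|_{-5}\ge c|w|_{-1}$. By (2.2), $|y|_{-4}\le C|w|_{-1}$. Both claims follow. ∎

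**Proposition 5.2.** *There are $C_1,\kappa>0$ with the following property. Let $0<\varepsilon\le1$, $\tau>0$ and $0<\delta<1$. Let $\omega,w$ solve (1.1)–(1.2) with deterministic $f$, $\omega_0$ and $w_0\ne0$, where $\Lambda(w_0)\le L$. Put*
$$\Gamma=L+\tau^{-1}+e^\tau+\varepsilon^{-1}+\sup_{[0,\tau]}\|f\|.$$
*Then*
$$\mathbb P\Big(\sup_{[0,\tau]}\|\omega\|\le\tau^{-1},\ \ |w(\tau)|\le\delta|w_0|\Big)\le\Gamma^{C_1}\delta^\kappa.$$

*Proof.* Assume $|w_0|=1$ and $\|\omega_0\|\le1/\tau$. Write $a\lesssim b$ for $a\le\Gamma^Cb$. Since $\Gamma\ge2$, this notation absorbs constants. Put
$$\sigma=\delta^{1/(\alpha+3)},\qquad \kappa=\frac1{2\alpha+6}.$$
We must show that the probability is $\lesssim\sigma^{1/2}$. We may assume $\sigma\le\Gamma^{-C_2}$ for a large constant $C_2\ge1$, since otherwise this is trivial. In particular $\sigma\le\tau$.

The noise is additive, so solutions are functions of the path $W$. Let $\mathcal E$ be the set of paths for which the event in the statement holds and also $\sup_{[0,\sigma]}|W|_1\le\sigma^{1/4}$. By Doob's inequality, this last condition fails with probability at most $C\sigma^{1/2}$.

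With $\omega_*=P_{1/\sigma}\omega_0$, equation (1.1) gives, on $\mathcal E$,
$$\sup_{[0,\sigma]}|\omega-\omega_*|_1\lesssim\sigma^{1/4}.\tag{5.1}$$

*Step 1: a direction in noise space.* Take $\xi$ and $y_0=Q(\xi,w_0)$ from Lemma 5.1. Then $|\xi|_2\lesssim1$ and $|y_0|\lesssim1$. Let $\chi$ be the symmetric tent function of height $2$ supported on $[0,\sigma]$, so that $\int\chi=\sigma$. Define
$$\zeta=\chi'\xi-\chi\,\big(\nu\Delta\xi-Q(\omega_*,\xi)\big),\qquad h(t)=\varepsilon^{-1}\int_0^t\zeta.$$
Both the norm and the frequencies of $\zeta(t)$ are $\lesssim\sigma^{-1}$. By (N), the Cameron–Martin norm of $h$ satisfies
$$\|h\|_{CM}\lesssim\sigma^{-\alpha-1}.\tag{5.2}$$
We will prove that
$$W\in\mathcal E\ \text{ and }\ W+\beta h\in\mathcal E\quad\Longrightarrow\quad|\beta|\lesssim\delta/\sigma.\tag{5.3}$$

*Step 2: the two vorticities.* Mark the objects belonging to $W+\beta h$ with a tilde. Put $\bar\omega=(\omega+\tilde\omega)/2$ and $r=\tilde\omega-\omega-\beta\chi\xi$. Since $B(\tilde\omega,\tilde\omega)-B(\omega,\omega)=Q(\bar\omega,\tilde\omega-\omega)$, we have
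$$\partial_tr=\nu\Delta r-Q(\bar\omega,r)-\beta\chi\,Q(\bar\omega-\omega_*,\xi),\qquad r(0)=0.$$
By (2.2), (2.5) and (5.1),
$$\sup_{[0,\tau]}|r|\lesssim|\beta|\sigma^{5/4}.$$

*Step 3: the two tangent vectors.* Duhamel's formula gives
$$\tilde w(\tau)-w(\tau)=-\beta\int_0^\sigma\chi(t)\tilde J_{t,\tau}Q(\xi,w(t))\,dt-\int_0^\tau\tilde J_{t,\tau}Q(r(t),w(t))\,dt.$$
By (2.2) and (2.5), the second integral is $\lesssim|\beta|\sigma^{5/4}$ in $H^{-5}$.

Also by (2.5), $|w(t)|_1\lesssim1$ and $|\tilde J_{0,t}y_0|\lesssim1$. Equation (1.2) then gives, for $t\le\sigma$,
$$|w(t)-w_0|_{-1}\lesssim\sigma,\qquad |\tilde J_{0,t}y_0-y_0|_{-4}\lesssim\sigma.$$
Hence $|\tilde J_{t,\tau}Q(\xi,w(t))-\tilde J_{0,\tau}y_0|_{-5}\lesssim\sigma$. Altogether,
$$\big|\tilde w(\tau)-w(\tau)+\beta\sigma\tilde J_{0,\tau}y_0\big|_{-5}\lesssim|\beta|\sigma^{5/4}.$$

By Lemma 5.1 and (2.6),
$$|\tilde J_{0,\tau}y_0|_{-5}\ge ce^{-C\tau}L^{-1/2}\ge\Gamma^{-C}.$$
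For $C_2$ large, the main term therefore dominates the error. We get $|\beta|\sigma\lesssim|\tilde w(\tau)-w(\tau)|\le2\delta$, which is (5.3).

*Step 4: conclusion.* Write $W=W'+Zh/\|h\|_{CM}$, where $Z$ is standard normal and independent of $W'$. Given $W'$, the values of $Z$ for which $W\in\mathcal E$ form a set of diameter $\lesssim\delta\sigma^{-\alpha-2}=\sigma$, by (5.2) and (5.3). Hence $\mathbb P(\mathcal E)\lesssim\sigma$. ∎

## 6. Proof of Theorem 1

### 6.1 The pulse

With $C_0$ from (2.7) and $C_1,\kappa$ from Proposition 5.2, set
$$C_*=(2C_1+1)/\kappa,\qquad \Lambda_*=C_0(1+C_*).$$
These numbers are fixed before the force is chosen. Choose integers $N_0\ge3\sqrt{\Lambda_*}$ and $p\ge3$ with $\log(p-1)>\lambda$.

Apply the construction of Section 4 with $T=R=1$, taking $\varphi^1,\dots,\varphi^d$ to be the basis of $H_{N_0}$. Let $f_0$ be the resulting pulse. It has two properties.

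**(P1)** If $|\omega|$ is small enough and $\Lambda(w)\le\Lambda_*$, then $w$ lies in the cone $\mathcal C$ at $\omega$.

Indeed, $|(I-P_{N_0})w|\le|w|/3$. At $\omega=0$, the derivative of the coordinate map is a multiple of an isometry taking $H_{N_0}$ to the $\theta$-directions. The claim follows by continuity.

**(P2)** There is $\eta_0>0$ such that the time-one map of (1.1) with force $f_0$ is admissible whenever $\sup_{[0,1]}\|\varepsilon W\|\le\eta_0$.

Indeed, the time-one map and its derivative depend continuously on the path $\varepsilon W\in C([0,1];H^{10})$, uniformly on bounded subsets of $H$. To see this, subtract $\varepsilon W$ and apply Gronwall's inequality to the difference equations, using $|\langle Q(\omega,y),y\rangle|\le C|\omega|_1|y|_1|y|$. The noiseless map is admissible with a margin of $\frac18$.

From now on constants may depend on $f_0$ but not on $\varepsilon$, and $\varepsilon$ is small. The force $f$ is as in Theorem 1, with period $T=2n+m$. Note that $\sup\|f\|$ does not depend on $\varepsilon$.

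### 6.2 Moments of the vorticity

The product estimate and interpolation give
$$|\langle B(\omega,\omega),\omega\rangle_{10}|\le C|\omega|_{11}\big(|\omega|_{1/2}|\omega|_{10}+|\omega|_{3/2}|\omega|_9\big)\le C|\omega|_{11}^{2-1/22}|\omega|^{1+1/22}.$$
By Itô's formula and Young's inequality,
$$\begin{aligned}d|\omega|^2&\le\big(-\nu|\omega|^2+C\|f\|^2+C\varepsilon^2\big)dt+2\varepsilon\langle\omega,dW\rangle,\\ d\|\omega\|^2&\le\big(-\nu\|\omega\|^2+C|\omega|^{46}+C\|f\|^2+C\varepsilon^2\big)dt+2\varepsilon\langle\omega,dW\rangle_{10}.\end{aligned}\tag{6.1}$$
In the standard way [11, Chapter 2], these inequalities give the existence of a stationary measure. They also show that a solution started from any stationary measure has continuous $H^{10}$ paths and satisfies
$$\sup_{t\ge0}\ \mathbb E\sup_{[t,t+1]}\|\omega\|^q\le C_q\qquad(q<\infty).\tag{6.2}$$
The force enters $C_q$ only through $\sup\|f\|$, so $C_q$ does not depend on $\varepsilon$. Fix such a solution, started from an ergodic stationary measure.

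Measure time from the start of a pause. For $t\le2n$, the first line of (6.1) gives $\mathbb E|\omega(t)|^2\le C(e^{-\nu t}+\varepsilon^2)$. By Cauchy–Schwarz and (6.2),
$$\mathbb E|\omega(t)|^{46}\le C(e^{-\nu t/2}+\varepsilon).$$
The second line of (6.1) gives the same bound for $\mathbb E\|\omega(t)\|^2$. Since $n\ge\ell^2$, both quantities are at most $C\varepsilon$ on $[n,2n]$. Integrating that line again and applying Doob's inequality, we get
$$\mathbb E\sup_{[n,2n]}\|\omega\|^2\le Cn\varepsilon.\tag{6.3}$$

### 6.3 Moments of the tangent frequency

Let $w$ solve (1.2) with $w(0)=\cos x_1$, and write $\Lambda(t)=\Lambda(w(t))$.

**Lemma 6.1.** *For $t\ge1$ and $L\ge\ell^2$, we have $\mathbb P(\Lambda(t)>L)\le CL^{-3}$.*

*Proof.* Let $\tau=L^{-1/4}$ and $t'\ge\tau$. By (6.2) with $q=12$, we have $\|\omega\|\le1/\tau$ on $[t'-\tau,t']$ outside an event of probability $CL^{-3}$. If this bound holds and $\Lambda(t')>L$, then (2.7) gives
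$$|w(t')|\le e^{-cL^{3/4}}|w(t'-\tau)|.$$

On the event $\Lambda(t'-\tau)\le L^2$, apply Proposition 5.2 conditionally on the past at time $t'-\tau$. Since $\varepsilon^{-1}\le e^{\sqrt L}$, we have $\Gamma\le Ce^{\sqrt L}$. The resulting probability is at most $C\exp(C_1\sqrt L-c\kappa L^{3/4})\le CL^{-3}$. Thus
$$\mathbb P(\Lambda(t')>L)\le\mathbb P\big(\Lambda(t'-L^{-1/4})>L^2\big)+CL^{-3}.$$

Iterate this from $t'=t$ with the thresholds $L,L^2,L^4,\dots$. For $L\ge16$, the time steps sum to at most $1$. By (2.4), $\sup_{[0,t]}\Lambda$ is finite almost surely, so the remaining probability tends to zero. The errors sum to at most $CL^{-3}$. ∎

By (2.4), $\frac d{dt}\log|w|\ge-D(t)$, where $D(t)=\nu\Lambda(t)+C\|\omega(t)\|$. Lemma 6.1 and (6.2) give
$$\big(\mathbb ED(t)^2\big)^{1/2}\le C\ell^2\qquad(t\ge1).\tag{6.4}$$

### 6.4 Growth over one period

Consider any period other than the first, and measure time from its start. Let $\mathcal G$ be the event on which all of the following hold:

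1. $\|\omega\|\le1/n$ on $[n,2n]$;
2. $\Lambda(n)\le1/\varepsilon$;
3. $|w(2n)|>e^{-C_*n}|w(n)|$;
4. during each of the $m$ pulses, the increments of $\varepsilon W$ stay below $\eta_0$ in $H^{10}$.

Condition 1 fails with probability at most $Cn^3\varepsilon$, by (6.3). Condition 2 fails with probability at most $C\varepsilon^3$, by Lemma 6.1. Condition 4 fails with probability at most $Cm\varepsilon^2$, by Doob's inequality.

For condition 3, apply Proposition 5.2 conditionally at time $n$, with $\tau=n$, $L=1/\varepsilon$ and $f=0$. Here $\Gamma\le e^{2n}$. So the probability that conditions 1 and 2 hold but condition 3 fails is at most $e^{2C_1n-\kappa C_*n}=e^{-n}$. Hence
$$\mathbb P(\mathcal G^c)\le\varepsilon^{1/2}.$$

On $\mathcal G$, inequality (2.7) gives $\Lambda(2n)\le\Lambda_*$. Also $|\omega(2n)|\le1/n$. By (P1), $\omega(2n)$ lies in $U$ and $w(2n)$ lies in the cone. By (P2), the next $m$ time-one maps are admissible. Therefore
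$$|w(T)|\ge c(p-1)^m|w(2n)|\qquad\text{on }\mathcal G.$$

Using the bound $-D$ in all other cases, we obtain
$$\log\frac{|w(T)|}{|w(0)|}\ge\mathbf 1_{\mathcal G}\big(m\log(p-1)-C\big)-\int_0^{2n}D\,dt-\mathbf 1_{\mathcal G^c}\int_{2n}^TD\,dt.$$
By (6.4) and Cauchy–Schwarz,
$$\mathbb E\log\frac{|w(T)|}{|w(0)|}\ge(1-\varepsilon^{1/2})\big(m\log(p-1)-C\big)-Cn\ell^2-C\varepsilon^{1/4}m\ell^2.$$
We have $n\ell^2=O(\ell^4)$ and $m\sim T\sim\ell^5$. So the right side, divided by $T$, tends to $\log(p-1)>\lambda$ as $\varepsilon\to0$. For $\varepsilon<\varepsilon_0$ it is therefore at least $\lambda T$, uniformly over the periods and the stationary measures.

Return to the original time variable and sum over periods. By stationarity,
$$\mathbb E\log\|J_{0,jT}\|_{H\to H}=\mathbb E\log\|J_{T,(j+1)T}\|_{H\to H}\ge\mathbb E\log\frac{|w((j+1)T)|}{|w(T)|}\ge j\lambda T.$$
The integrability needed for Kingman's theorem follows from (2.4) and (6.2). Hence $\lambda_1\ge\lambda$. ∎
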